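\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\bL}{\mathbf L}

\begin{document}
\title{An exact solution of the Ising model on maps of high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the ferromagnetic Ising model on cubic maps whose genus is proportional to their size. For every value of the ratio between genus and size, we obtain the free energy in any magnetic field, together with explicit formulas for the critical temperature and the spontaneous magnetization. The critical curve joins the Boulatov--Kazakov point of planar maps to the critical point of the trivalent tree. The transition, which is of third order on planar maps, is of second order as soon as the ratio is positive.

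These results follow from one formula, which expresses the growth in $g$ of the genus $g$ generating function of a loop model in terms of planar maps only. Its proof relies on the Tutte equation and on positivity, and makes no use of the KP hierarchy.
\end{abstract}

\maketitle

\section{Introduction and main results}

By a \emph{map} we mean a cellular embedding of a finite connected multigraph in a closed oriented surface, up to orientation-preserving homeomorphism. It is \emph{rooted} if a half-edge is distinguished, and \emph{cubic} if all its vertices have degree~$3$. A cubic map with $2n$ vertices has $3n$ edges and genus at most $(n+1)/2$. Its dual is a triangulation.

For $\beta>0$ and $H\in\mathbb R$, the \emph{Ising partition function} in size $n$ and genus $g$ is
\[
Z_g^n(\beta,H)=\sum_{\mathfrak m}\ \sum_{\sigma}\exp\Big(\beta\sum_{\text{edges }uv}\sigma_u\sigma_v+H\sum_v\sigma_v\Big),
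\]
where $\mathfrak m$ ranges over rooted cubic maps of genus $g$ with $2n$ vertices, and $\sigma$ over assignments of $\pm1$ to the vertices. We study the \emph{high genus} regime $g/n\to\theta\in(0,\frac12)$.

For maps without spins, this regime became accessible through recurrence formulas such as those of Goulden and Jackson~\cite{GJ} and Carrell and Chapuy~\cite{CC}, and the growth rate was found by Budzinski and Louf~\cite{BL1,BL2}. A recurrence for $Z_g^n$ was derived in~\cite{BMCL} with the high genus regime in view. As far as we know, the Ising free energy was not known for any such~$\theta$.

\begin{theorem}\label{thm:ising}
Let $g/n\to\theta\in(0,\frac12)$. There is a function $f$, given by~\eqref{eq:f} below, such that
\[
Z_g^n(\beta,H)=n^{2g}\exp\big(nf(\theta,\beta,H)+o(n)\big).
\]
Let $M=\frac12\partial_Hf(\theta,\beta,0^+)$ be the spontaneous magnetization. Define $\beta_c(\theta)$ by
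\begin{equation}\label{eq:crit}
e^{2\beta_c}=1+2\sqrt{1+6\kappa},\qquad
\theta=\frac12-\frac{3\kappa(4+\kappa)}{2(2+13\kappa)}\cdot\frac{\artanh\sqrt{1-\kappa}}{\sqrt{1-\kappa}},
\end{equation}
the second equation having a unique solution $\kappa\in(0,1)$. Then:
\begin{enumerate}
\item $M=0$ for $\beta\le\beta_c$ and $M>0$ for $\beta>\beta_c$. As $\beta\downarrow\beta_c$, the ratio $M/\sqrt{\beta-\beta_c}$ has a finite positive limit.
\item Near $\beta_c$, the function $\beta\mapsto f(\theta,\beta,0)$ is $C^1$ and is analytic up to $\beta_c$ on each side. Its second derivative has a positive jump at $\beta_c$.
\end{enumerate}
\end{theorem}

As $\theta$ goes from $0$ to $\frac12$, the number $e^{2\beta_c}$ decreases from the planar value $1+2\sqrt7$ of~\cite{BK} to the value $3$ of the trivalent tree.

In zero field the whole solution is explicit. Put $\tau=\tanh\beta$, $v=1/\tau-1$ and $\rho_0=2v/(1+v)$. For $\rho\in(\rho_0,2)$, define $\kappa$ and $t>0$ by
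\begin{equation}\label{eq:param}
\kappa=\frac{\rho^2/v^2-(2-\rho)^2}{2(4-\rho)},\qquad
t^2=\frac{\kappa v^3(8-4\rho+\kappa\rho)}{8\rho^3}.
\end{equation}
Define also $\Delta\ge0$ by
\begin{equation}\label{eq:Delta}
\cosh^2\Delta=\frac1\kappa\quad(\rho\le1),\qquad
\cosh^2\Delta=\frac{(2-\rho)^2}{\kappa\rho}\quad(\rho\ge1).
\end{equation}
Then $\Delta$ decreases from $+\infty$ at $\rho_0$ to $0$ at some $\rho_c<2$. We set $A=2t^{-2}\int_\rho^{\rho_c}\Delta\,d(t^2)$.

\begin{theorem}\label{thm:explicit}
For $\theta\in(0,\frac12)$ and $\beta>0$, there is a unique $\rho\in(\rho_0,\rho_c)$ such that $\theta=A/(2A+4\Delta)$. For this value,
\[
f(\theta,\beta,0)=\log\frac{4\cosh^3\beta}{t^2}+2\theta\log\frac{2\theta}{eA}.
\]
Moreover $M=0$ if $\rho\ge1$, and otherwise
\[
M=\frac{(1+\tau)\,\rho^2\sqrt{1-\rho}}{(1-\tau)^2\,(8+16\kappa-6\rho-3\kappa\rho)}.
\]
\end{theorem}

Both theorems come from a result on a larger class of models. A \emph{decoration} of a cubic map consists of a set of \emph{solid} edges and a set of half-edges of non-solid edges, called \emph{ends}. We require that at each vertex, either zero or two half-edges are solid or are ends. A decoration thus forms disjoint closed \emph{loops} and open \emph{strands}. We give a weight $t>0$ to each vertex, $\tau>0$ to each solid edge, $\varepsilon\in\mathbb R$ to each end and $\lambda>0$ to each loop. The number of ends is even, so all weights are nonnegative. This is the $O(\lambda)$ loop model in a field.

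We also allow $k\ge1$ labelled \emph{boundary vertices}, of degrees $\ell_1,\dots,\ell_k\geq1$. Each of them has weight $1$ and a distinguished half-edge, and none of its half-edges is solid or an end. Let $W_g(\ell_1,\dots,\ell_k)$ be the total weight of such maps of genus $g$. For planar maps we write $D_\ell=W_0(\ell)$ and $D_0=1$, and we let $t_c$ be the radius of convergence of $D_2$ as a series in $t$. For $t<t_c$, put
\[
h=t\tau,\qquad x_*=\frac1{2h},\qquad b=\lim_{\ell\to\infty}D_\ell^{1/\ell},\qquad G(x)=\sum_{\ell\ge0}\frac{D_\ell}{x^{\ell+1}}.
\]
We will see that $b<x_*$. For $b\le x<x_*$, define
\begin{gather}
U(x)=\frac{tx^3}3+\frac{\varepsilon^2tx^3}{1-2hx},\qquad
y(x)=x-U'(x)-\lambda G\Big(\frac1h-x\Big)-2G(x),\label{eq:y}\\
I(x)=\int_b^xy,\qquad A(t)=\sup_{b\le x<x_*}I(x).\label{eq:A}
\end{gather}
These quantities involve planar maps only. Our main formula is the following.

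\begin{theorem}\label{thm:main}
For $0<t<t_c$ we have, as $g\to\infty$,
\[
W_g(2)=(2g)!\;A(t)^{-2g}\,e^{o(g)}.
\]
\end{theorem}

\begin{corollary}\label{cor:size}
Let $g/n\to\theta\in(0,\frac12)$. The total weight of rooted decorated cubic maps of genus $g$ with $2n$ vertices, without the factor $t^{2n}$, is
\[
(2g)!\,\Big(\inf_{0<t<t_c}t^{-2}A(t)^{-2\theta}\Big)^ne^{o(n)}.
\]
\end{corollary}

The Ising model is the case $\lambda=1$. Indeed, for $\sigma,\sigma'=\pm1$,
\[
e^{\beta\sigma\sigma'+H(\sigma+\sigma')/3}=\Xi\,\big((1+\varepsilon\sigma)(1+\varepsilon\sigma')+\tau\sigma\sigma'\big),
\]
where
\begin{equation}\label{eq:dict}
\Xi=\frac{e^\beta\cosh\frac{2H}3+e^{-\beta}}2,\qquad
\varepsilon=\frac{e^\beta\sinh\frac{2H}3}{2\Xi},\qquad
\tau=\frac{\sinh2\beta}{2\Xi^2}.
\end{equation}
Expanding the product over edges and summing over spins gives $4^n\Xi^{3n}$ times the sum over decorations. Corollary~\ref{cor:size} therefore proves the first assertion of Theorem~\ref{thm:ising}, with
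\begin{equation}\label{eq:f}
f=\log(4\Xi^3)+\inf_{0<t<t_c}\Big(2\theta\log\frac{2\theta}{eA(t)}-2\log t\Big).
\end{equation}
We will see that the phase transition occurs when the supremum in~\eqref{eq:A} reaches the endpoint~$x_*$.

Section~\ref{sec:main} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:size}. In Section~\ref{sec:ising} we compute $A$ for the Ising model and deduce Theorems~\ref{thm:ising} and~\ref{thm:explicit}. In Section~\ref{sec:disc} we discuss earlier work and the limits of the method.

\section{Proof of the main formula}\label{sec:main}

\subsection{The Tutte equation and planar maps}

We work with the dual triangulation. Boundary vertices become faces, which we call \emph{boundaries}. Cutting along all non-solid edges splits the rest of the surface into pieces of three kinds: undecorated triangles, strips of triangles covered by a strand, and rings of triangles covered by a loop.

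A strip of $i\ge1$ triangles is an $(i+2)$-gon, and there are $(i+2)2^{i-1}$ such strips with a distinguished side. Hence the total weight $q_j$ of pieces that are $j$-gons with a distinguished side satisfies $\sum_jq_jx^j/j=U(x)$. Rings with $j\ge1$ sides on one border, one of them distinguished, and $j'\ge0$ sides on the other have total weight
\[
r_{j,j'}=\lambda\binom{j+j'-1}{j'}h^{j+j'}.
\]
Let $\bL=(\ell_2,\dots,\ell_k)$. The distinguished side of the first boundary is glued to a polygon, to another boundary, to the same boundary, or to a ring. This gives the Tutte equation (compare~\cite{BE}):
\begin{multline}\label{eq:tutte}
W_g(\ell,\bL)=\sum_jq_jW_g(\ell+j-2,\bL)+\sum_{i=2}^k\ell_iW_g(\ell+\ell_i-2,\bL\setminus\ell_i)\\
+\sum_{i+i'=\ell-2}\widetilde W_g(i,i';\bL)+\sum_{j,j'}r_{j,j'}\widetilde W_g(\ell+j-2,j';\bL),
\end{multline}
where
\[
\widetilde W_g(i,i';\bL)=W_{g-1}(i,i',\bL)+\sum_{\substack{g_1+g_2=g\\ \bL_1\sqcup\bL_2=\bL}}W_{g_1}(i,\bL_1)W_{g_2}(i',\bL_2).
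\]
A term with a boundary of length $0$ vanishes, except for $D_0=1$. We call the second sum in~\eqref{eq:tutte} the \emph{merges} and the third sum the \emph{splits}.

For $g=0$ and $k=1$, equation~\eqref{eq:tutte} is the Tutte equation of undecorated planar maps with face weights $\hat q_j=q_j+\sum_{j'}r_{j,j'}D_{j'}$. We use one classical result on such maps.

\begin{proposition}[One-cut lemma, see~\cite{BBG,BG}]\label{prop:onecut}
Let $\hat q_j\ge0$, with $\hat q_3>0$, be face weights for which all the $D_\ell$ are finite. Then the $D_\ell$ are the moments of a probability measure with support $[a,b]$, where $|a|<b$. We have $a,b=S\mp2\sqrt R$, where $R$ and $S$ are series in the $\hat q_j$ with nonnegative coefficients that count pointed maps. If $V(x)=x-\sum_j\hat q_jx^{j-1}$ converges in a disc of radius larger than $b$, then in this disc
\[
V(x)-2G(x)=\frac{\sqrt{(x-a)(x-b)}}{2\pi i}\oint\frac{V(\xi)\,d\xi}{(\xi-x)\sqrt{(\xi-a)(\xi-b)}},
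\]
the contour surrounding $x$ and $[a,b]$.
\end{proposition}

In our case $V(x)=x-U'(x)-\lambda G(1/h-x)$, so that $V-2G=y$. We will often use the identity
\begin{equation}\label{eq:phi}
\varphi(x):=\sum_j\hat q_jx^{j-2}+2\sum_{i\ge0}D_ix^{-i-2}=1-\frac{y(x)}x.
\end{equation}

\begin{lemma}\label{lem:planar}
Let $0<t<t_c$.
\begin{enumerate}
\item We have $b<x_*$, $D_\ell\le b^\ell$ and $D_{\ell+1}/D_\ell\to b$. The number $b$ is analytic and strictly increasing in $t$.
\item The function $y$ is strictly concave and $y(b)=0$. There is $x_1\in(b,x_*]$ such that $y>0$ on $(b,x_1)$ and $y<0$ on $(x_1,x_*)$. Either $x_1=x_*$ or $y(x_1)=0$, and in both cases $A=I(x_1)$.
\item The function $I$ is analytic in $(x,t)$ for $b<x<x_*$, and also near $x_*$ if $\varepsilon=0$. The function $A$ is $C^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:tutte} we have $tD_{\ell+1}\le D_\ell$ and $D_1^2\le D_4$. So all the $D_\ell$ are finite and Proposition~\ref{prop:onecut} applies. The inequality $D_2\ge\sum_jr_{j,j}D_j^2$ forces $2hb\le1$. The same holds for any $t'\in(t,t_c)$, where $h$ is strictly larger and $b$ is no smaller, so $b<x_*$.

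Pointing multiplies coefficients by at most a polynomial factor, so $R$ and $S$ are analytic in $t<t_c$. Proposition~\ref{prop:onecut} then gives $y(b)=0$ and the analyticity of~$I$. Strict concavity of $y$ is clear from~\eqref{eq:y}.

Let $b'=b(t')$. By~\eqref{eq:phi}, $\varphi_t(b')<\varphi_{t'}(b')=1$, which means $y_t(b')>0$. Hence $b'>b$, and (2) follows by concavity. If $\varepsilon\ne0$, then $y\to-\infty$ at $x_*$, so $x_1<x_*$. In all cases $A$ is the maximum of an analytic function with a unique maximizer, so it is $C^1$.
\end{proof}

\subsection{The upper bound}

The \emph{complexity} of a type $(g;\ell_1,\dots,\ell_k)$ is $m=2g-2+k$, and its \emph{total length} is $p=\sum_i\ell_i$. The type of a disc has complexity $-1$.

Fix $g$ and $\bL$ with $m\ge0$, and put $F(\ell)=W_g(\ell,\bL)$. The terms of~\eqref{eq:tutte} that do not lower the complexity are the first sum and the products in which one factor is a disc. They add up to
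\[
\K F(\ell)=\sum_j\hat q_jF(\ell+j-2)+2\sum_{i\ge0}D_iF(\ell-2-i)+\sum_{j,j'}r_{j,j'}D_{\ell+j-2}F(j'),
\]
where $F(\ell)=0$ for $\ell\le0$. Let $\mathcal S(\ell)$ be the sum of the other terms. Each use of~\eqref{eq:tutte} removes an edge, so
\[
F=\G\mathcal S,\qquad\text{where }\G=\sum_{s\ge0}\K^s.
\]
We write $x^\bullet$ for the sequence $\ell\mapsto x^\ell$.

\begin{lemma}\label{lem:green}
Let $b<x_-<x_+<x_1$. There are $b'\in(b,x_-)$ and $C$ such that, for $x\in[x_-,x_+]$,
\[
\G b^\bullet(\ell)\le Cb'^\ell,\qquad \G x^\bullet(\ell)\le\frac x{y(x)}\big(x^\ell+Cb'^\ell\big).
\]
\end{lemma}

\begin{proof}
Take $t'\in(t,t_c)$ with $b'=b(t')<x_-$, and let $D'$ be the planar series at $t'$. In the planar case, the right-hand side of~\eqref{eq:tutte} is a quadratic function of $D$ with nonnegative coefficients, and its differential is~$\K$. Hence $E=D'-D\geq0$ satisfies
\[
E(\ell)\ge\K E(\ell)+(t'-t)D'_{\ell+1}.
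\]
Since $b'>b$, we have $D'_{\ell+1}\ge cb^\ell$ for some $c>0$. Iterating gives $\G b^\bullet\le CE\le Cb'^\bullet$.

Next, $\K x^\bullet\le\varphi(x)x^\bullet+Cb^\bullet$, because $h(b+x)<1$. By~\eqref{eq:phi}, this reads
\[
\frac{y(x)}x\,x^\bullet\le x^\bullet-\K x^\bullet+Cb^\bullet.
\]
Apply the partial sums of $\G$ and telescope.
\end{proof}

Fix $x_\pm$ as in the lemma, and put $\zeta=b'/x_-<1$. We can choose $C_0$ so that $\omega(\ell)=1+C_0\zeta^\ell$ satisfies, for $x\in[x_-,x_+]$,
\begin{align}
\G\big[x^\bullet+\zeta^{-1}x\mathbf 1_{\{\bullet=1\}}\big](\ell)&\le\frac x{y(x)}\,x^\ell\omega(\ell),\label{eq:G1}\\
\G\big[\bullet\,x^\bullet\big](\ell)&\le\frac x{y(x)}\,x^\ell\omega(\ell)\,(\ell+C).\label{eq:G2}
\end{align}
For~\eqref{eq:G2}, use $\ell'\le\ell+s^{-1}e^{s(\ell'-\ell)}$ and apply the lemma at $xe^s$, for a small fixed $s>0$.

The only type of complexity $0$ is the cylinder. For it, $\mathcal S(\ell)=\ell_2D_{\ell+\ell_2-2}$, so there is $K$ with
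\begin{equation}\label{eq:cyl}
W_0(\ell_1,\ell_2)\le Kb'^{\ell_1+\ell_2}.
\end{equation}

Fix $\delta\in(0,1)$. For $\eta>0$ and $m_*\ge1$, set
\[
J(x)=(1-\delta)\int_{x_-}^xy,\qquad c_k=\prod_{i=1}^{k-1}(1+\eta i),\qquad \alpha_m=\prod_{i=1}^m\sqrt{i\max(i,m_*)}.
\]

\begin{proposition}\label{prop:upper}
For $\eta$ small enough and then $m_*$ large enough, every type of complexity $m\ge0$ satisfies, for all $x\in(x_-,x_+]$,
\[
W_g(\ell_1,\dots,\ell_k)\le\Psi:=K\alpha_mc_k\frac{x^p}{J(x)^m}\prod_{i=1}^k\omega(\ell_i).
\]
\end{proposition}

\begin{proof}
We argue by induction on $m$, the case $m=0$ being~\eqref{eq:cyl}. Constants $C$ do not depend on $\eta$ or $m_*$, and constants $C_\eta$ do not depend on $m_*$.

Let $m\ge1$. It suffices to prove the bound at the point $x$ that minimizes $x^pJ(x)^{-m}$ on $(x_-,x_+]$. This point exists because $J(x_-)=0$. The derivative there is nonpositive, so
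\begin{equation}\label{eq:opt}
pJ(x)\le(1-\delta)\,m\,x\,y(x).
\end{equation}
We use the induction hypothesis at this same $x$.

By symmetry we may assume that $\ell=\ell_1$ is the shortest boundary, so that $k\ell\le p$. We bound $\mathcal S(\ell')$ for every $\ell'\geq 1$, in units of
\[
\Psi^\circ=K\alpha_{m-1}c_k\,x^{p-\ell-2}J(x)^{1-m}\prod_{i\ge2}\omega(\ell_i).
\]

\emph{Merges.} We have $\omega(\ell'+\ell_i-2)\le\omega(\ell_i)$ for $\ell'\ge2$, and $\omega(\ell_i-1)\le\zeta^{-1}\omega(\ell_i)$. So the merges contribute at most
\[
(p-\ell)\,x^{\ell'}\big(1+\zeta^{-1}\mathbf 1_{\{\ell'=1\}}\big).
\]

\emph{Terms of genus $g-1$.} We have $\sum_{i+i'=\ell'-2}\omega(i)\omega(i')\le\ell'+C$. Also $\sum r_{j,j'}x^{j+j'}\le C$, since $x_+<x_*$. These terms therefore contribute at most $(1+\eta k)(\ell'+C)x^{\ell'}$.

\emph{Products.} The two factors have complexities $0\le m_1\le m_2$, with $m_1+m_2=m-1$. They receive $j_1$ and $j_2$ boundaries from $\bL$, where $j_1\le m_1+1$.

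The sequence $c_{j+1}/(\eta^jj!)=\binom{j+1/\eta}j$ is increasing and grows polynomially. Hence
\[
\binom{k-1}{j_1}\frac{c_{j_1+1}c_{j_2+1}}{c_k}\le\binom{j_1+1/\eta}{j_1}\le C_\eta(m_1+2)^{1/\eta}.
\]
The sequence $\alpha_m/\sqrt{m!}$ is log-convex and starts at $1$. Hence
\[
\alpha_{m_1}\alpha_{m_2}\le\alpha_{m-1}\binom{m-1}{m_1}^{-1/2}.
\]
For $m_1\ge1$ we have $\binom{m-1}{m_1}\ge\frac{m-1}{m_1}2^{m_1-1}$. Summing over $j_1$, $m_1$ and the lengths, the products with $m_1\ge1$ contribute at most $C_\eta m^{-1/2}\ell'x^{\ell'}$.

When $m_1=0$, the first factor is a cylinder. In a split, the bound~\eqref{eq:cyl} makes the sum over its new length geometric. For a ring, the sum over $j,j'$ converges as above. These products contribute at most $C_\eta x^{\ell'}$.

\smallskip
We now apply $\G$, using \eqref{eq:G1}, \eqref{eq:G2} and $k\ell\le p$. This gives
\[
\frac{W_g(\ell,\bL)}\Psi\le\frac{\alpha_{m-1}}{\alpha_m}\cdot\frac{J(x)}{xy(x)}\Big(\big(1+\eta+C_\eta m^{-1/2}\big)p+C\eta k+C_\eta\Big).
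\]
Here $\alpha_{m-1}/\alpha_m\le\min\big(1/m,(mm_*)^{-1/2}\big)$, $k\le3m$, and $J/(xy)\le C$. With~\eqref{eq:opt}, the right-hand side is at most
\[
(1-\delta)(1+\eta)+C\eta+C_\eta m_*^{-1/2}.
\]
This is less than $1$ for $\eta$ small and then $m_*$ large.
\end{proof}

Since $\alpha_m=O(m!)$, we obtain $W_g(2)=O\big((2g)!\,J(x_+)^{-2g}\big)$. Letting $\delta\to0$, $x_-\downarrow b$ and $x_+\uparrow x_1$ gives the upper bound in Theorem~\ref{thm:main}.

\subsection{The lower bound}

We start with a crude estimate. By~\eqref{eq:tutte}, we have $W_g(\ell)\ge tW_g(\ell+1)$ and $W_g(\ell+2)\ge W_g(\ell)$. Moreover $W_g(4g)$ is at least the number $(4g)!/(4^g(2g+1)!)$ of gluings of a $4g$-gon into a surface of genus $g$~\cite{HZ}. Merging all boundaries first, we get an absolute constant $c>0$ such that, for $g\ge1$ and all $\ell_i\ge2$,
\begin{equation}\label{eq:crude}
W_g(\ell_1,\dots,\ell_k)\ge c\,\min(t,1)^{4g}(2g)!.
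\end{equation}

Fix $b<x_-<x_+<x_1$, a small $\delta>0$ and an integer $T$. Let $\varphi_T$ be the series~\eqref{eq:phi} restricted to $i,j\le T$, and write
\[
\Theta_T(x)=x^{-2}\sum_{s=0}^T\varphi_T(x)^s=\sum_d\pi_dx^d.
\]
This is a Laurent polynomial with nonnegative coefficients. As $T\to\infty$, it converges to $1/(xy(x))$ in $C^1([x_-,x_+])$.

Call a type \emph{good} if it has at most $1+1/\delta$ boundaries, all of length at least $\ell_0=T(T+2)+4$. Let $\mu(m,p)$ be the minimum of $W$ over good types of complexity $m$ and total length $p$.

\begin{lemma}\label{lem:step}
If $m$ and $p$ are large enough in terms of $\delta$ and $T$, then
\[
\mu(m,p)\ge(1-\delta)\,p\sum_d\pi_d\,\mu(m-1,p+d).
\]
\end{lemma}

\begin{proof}
Apply~\eqref{eq:tutte} repeatedly to the shortest boundary, of length $\ell$. Keep at most $T$ steps taken from the first two sums of $\K$, with $i,j\le T$, followed by one merge or one split of genus $g-1$. The sequences of steps that change the total length by $d$ have weight $\pi_d$, apart from the number of choices in the last step.

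If $\ell<\delta p$, keep only merges in the last step. There are $p-\ell\ge(1-\delta)p$ choices. Otherwise $k\le1/\delta$, and we keep the merges together with the splits whose two new boundaries have length at least $\ell_0$. There are then $p-O(T^2)$ choices. In both cases the resulting type is good.
\end{proof}

Put $m_0=2g-2$, $N=m_0/I(x_+)$ and $m_1=\lceil NI(x_-)\rceil$. For $m_1\le m\le m_0$, define $x^{(m)}\in[x_-,x_+]$ and $p_m$ by
\[
NI(x^{(m)})=m,\qquad p_m=Nx^{(m)}y(x^{(m)}).
\]
We follow the terms of~\eqref{eq:tutte} for which the total length stays close to $p_m$.

The first step uses one long ring. Let $P=\lfloor p_{m_0}\rfloor$. The rings with $j+j'=P$ and $j,j'\ge P/3$ have total weight at least $c\,(2h)^P$. Therefore
\begin{equation}\label{eq:start}
W_g(2)\ge c\,x_*^{-P}\mu(m_0,P).
\end{equation}

For $m_1<m\le m_0$, let $d_m$ be independent random variables with
\[
\mathbb P(d_m=d)=\pi_d\,(x^{(m)})^d/\Theta_T(x^{(m)}).
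\]
As $T\to\infty$, the mean of $d_m$ tends uniformly to $-(xy)'/y$ evaluated at $x^{(m)}$. This limit equals $p_{m-1}-p_m+O(1/N)$.

Take $T$ large and then $g$ large. By Kolmogorov's inequality, with probability at least $\frac12$ the walk $P+d_{m_0}+\dots+d_{m+1}$ stays within $\delta N$ of $p_m$ for all $m$. On this event, summation by parts gives
\[
-\sum_md_m\log x^{(m)}=p_{m_0}\log x_+-p_{m_1}\log x_--(m_0-m_1)+O(\delta N),
\]
because $\int_{x_-}^{x_+}Ny=m_0-m_1+O(1)$. The implied constants depend on $x_\pm$ but not on $\delta$. For large $T$ we also have $p_m\Theta_T(x^{(m)})\ge(1-\delta)N$.

Iterate Lemma~\ref{lem:step} from $m_0$ down to $m_1$, keep only the walks in this event, and bound the last factor by~\eqref{eq:crude}. Together with~\eqref{eq:start}, this yields
\[
\log W_g(2)\ge m_0\log\frac Ne+p_{m_0}\log\frac{x_+}{x_*}-p_{m_1}\log x_-+m_1\log\big(c'I(x_-)\big)-O(\delta N),
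\]
where $c'>0$ depends only on $t$.

The first term is at least $\log\big((2g)!A^{-2g}\big)-o(g)$. Divide the other terms by $g$, let $\delta\to0$, and then let $x_-\downarrow b$ and $x_+\uparrow x_1$. The second term tends to $0$, since either $x_1=x_*$ or $y(x_1)=0$. The third and fourth terms tend to $0$, since $y(b)=I(b)=0$. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Maps of fixed size}

\begin{proof}[Proof of Corollary~\ref{cor:size}]
Let $Y_g(n)=[t^{2n}]W_g(2)$. Erasing the boundary vertex shows that, for $g\ge1$, this counts decorated cubic maps rooted on a non-solid edge. At least a third of the edges are non-solid, so the quantity to be estimated lies between $Y_g(n)$ and $3Y_g(n)$. The upper bound follows from $Y_g(n)\le t^{-2n}W_g(2)$.

For the lower bound, view a map counted by $W_g(2)$ as a map with two legs. Joining two such maps in series gives
\[
Y_g(n+n')\ge Y_g(n)Y_0(n'),
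\]
because the joining edge is determined by the number of vertices before it. In particular $Y_0(n)=t_c^{-2n+o(n)}$, by Fekete's lemma.

By Theorem~\ref{thm:main}, $\Lambda(s)=-\log A(e^s)$ is a limit of convex functions, so it is convex. It is $C^1$ by Lemma~\ref{lem:planar}. By~\eqref{eq:crude} we have $\Lambda(s)\ge2s$ for $s<0$, hence $\Lambda'(-\infty)\le2<1/\theta$.

Take $t=e^s<t_c$ with $\Lambda'(s)<1/\theta$. By Chernoff's bound, the sum $\sum_{n'}Y_g(n')t^{2n'}$ concentrates on $n'=g\Lambda'(s)+o(g)$. For one such $n'$ we get
\[
Y_g(n)\ge Y_g(n')Y_0(n-n')\ge(2g)!\,A(t)^{-2g}t^{-2n}\,(t/t_c)^{2(n-n')}e^{-o(n)}.
\]
Let $s$ increase to the supremum of its allowed values. Then either $\Lambda'(s)\to1/\theta$ or $t\to t_c$. In both cases the exponential rate of $(t/t_c)^{2(n-n')}$ tends to $0$.
\end{proof}

\section{The Ising model}\label{sec:ising}

From now on $\lambda=1$. Except in Section~\ref{sec:magn}, we take $H=0$, so that $\varepsilon=0$, $\tau=\tanh\beta$ and $\Xi=\cosh\beta$.

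\subsection{A rational parametrization}

Put $z=x_*-x$ and $\widehat G(z)=G(x_*-z)$. The cut becomes $[z_b,z_a]=[x_*-b,x_*-a]\subset(0,\infty)$. With $v=1/\tau-1$, we have
\[
x-tx^2=\widehat V(z):=\frac{1-v^2}{4t}+vz-tz^2.
\]
Define
\[
\Phi_1=\widehat G(z)-\widehat V(z),\qquad \Phi_2=\widehat G(-z)-\widehat V(-z),\qquad \Phi_3=-\widehat G(z)-\widehat G(-z),
\]
so that $y=\Phi_3-\Phi_1$.

Take three copies of the $z$-sphere. Glue sheets $1$ and $3$ along $[z_b,z_a]$, and sheets $2$ and $3$ along $[-z_a,-z_b]$. The result is a sphere. By Proposition~\ref{prop:onecut}, the $\Phi_i$ define a meromorphic function $\Phi$ on it. This function is invariant under the involution $z\mapsto-z$ that exchanges sheets $1$ and $2$.

Choose a coordinate $w$ equal to $0$ and $\infty$ at the points $z=0$ and $z=\infty$ of sheet $3$, and equal to $1$ at the point $z=\infty$ of sheet $1$. The involution is then $w\mapsto-w$. The function $z$ is odd with simple poles at $\pm1$ and $\infty$. The function $\Phi$ is even, has double poles at $\pm1$ and vanishes at $\infty$. Writing $u=w^2-1$, we get
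\[
z=\frac\gamma t\,w\Big(1+\frac\kappa u\Big),\qquad \Phi=\frac{B_1}u+\frac{B_2}{u^2},
\]
with real coefficients.

As $w$ runs over $(0,1)$, the value of $z$ goes from $0$ to $z_b$ on sheet $3$, and then from $z_b$ to $-\infty$ on sheet $1$. Hence $\gamma>0$ and $0<\kappa<1$, and $z$ vanishes on sheet $1$ at $w_0=\sqrt{1-\kappa}$.

Near $w=1$ we have $\Phi=-\widehat V(z)-1/z+O(z^{-2})$. Comparing the coefficients of $u^{-2},u^{-1},u^0,u^1$ gives
\begin{gather*}
tB_2=\gamma^2\kappa^2,\qquad tB_1=\gamma\kappa\big(\gamma(\kappa+2)-v\big),\\
4\gamma^2(1+2\kappa)-2v\gamma(2+\kappa)=1-v^2,\qquad t^2=\kappa\gamma^2\big(\gamma-\tfrac{v(4-\kappa)}8\big).
\end{gather*}
With $\rho=v/\gamma$, the last two equations are~\eqref{eq:param}. Differentiating them at fixed $v$, we find
\begin{equation}\label{eq:deriv}
\frac{d\kappa}{d\rho}=\frac{4-2\rho+8\kappa-\kappa\rho}{\rho(4-\rho)},\qquad
\frac{d(t^2)}{d\rho}=\frac{v^3(1-\kappa)\big((2-\rho)^2-\kappa\rho\big)}{\rho^4(4-\rho)}.
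\end{equation}
Thus $\kappa$ increases on $(\rho_0,2)$, and $t$ increases on $(\rho_0,\rho_c)$ with nonzero derivative.

\begin{lemma}
As $t$ increases from $0$ to $t_c$, the parameter $\rho$ increases from $\rho_0$ to $\rho_c$.
\end{lemma}

\begin{proof}
The parameter $\rho$ depends continuously on $t$. As $t\to0$, we have $a,b\to\mp2$ and $x_*\to\infty$, so $z_a/z_b\to1$. This forces $\kappa\to0$ and $\gamma\sim tx_*$, that is, $\rho\to\rho_0$. By~\eqref{eq:param}, $t$ is a function of $\rho$, so $\rho$ is strictly increasing in $t$.

If $\rho_c\le1$, then $\rho$ cannot reach $\rho_c$, because $\kappa<1$. If $\rho_c>1$, it cannot cross $\rho_c$, because $d(t^2)/d\rho$ changes sign there.

Finally, $D_2$ can be read from the expansion of $\Phi$ at $w=1$, so it is rational in $\gamma,\kappa,t$. If $\rho$ tended to a limit smaller than $\rho_c$, then $D_2$ would be analytic at $t_c$. This contradicts Pringsheim's theorem.
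\end{proof}

\subsection{Computation of $A$}

The point $x=x_*$ corresponds to $w=0$ on sheet $3$ and to $w=w_0$ on sheet $1$. Hence $y(x_*)=\Phi(0)-\Phi(w_0)$, which gives
\begin{equation}\label{eq:ystar}
t\,y(x_*)=\frac{(1-\kappa)v^2(1-\rho)}{\rho^2}.
\end{equation}
So $x_1=x_*$ exactly when $\rho\le1$.

Let $w_3<w_1$ be the points of sheets $3$ and $1$ that lie above $x_1$. Then
\[
A=\int_{w_3}^{w_1}\Phi\,dz.
\]
We claim that $\artanh w_1-\artanh w_3$ is the number $\Delta$ of~\eqref{eq:Delta}. For $\rho\le1$ this is clear, since $w_3=0$ and $w_1=w_0$.

For $\rho>1$, both $z$ and $\Phi$ take the same value at $w_1$ and $w_3$. With $u_i=w_i^2-1$, these two conditions read
\[
u_1u_3=\kappa(1+w_1w_3),\qquad u_1+u_3=-(\kappa+2-\rho)(1+w_1w_3).
\]
Since $u_1u_3=w_1^2w_3^2-1-(u_1+u_3)$, they give $w_1w_3=\rho-1$. Therefore
\[
\cosh^2(\artanh w_1-\artanh w_3)=\frac{(1-w_1w_3)^2}{u_1u_3}=\frac{(2-\rho)^2}{\kappa\rho},
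\]
as claimed.

\begin{lemma}\label{lem:ode}
We have $-tA'(t)=2A+4\Delta$.
\end{lemma}

\begin{proof}
For $\nu$ near $1$, consider $\Phi^\nu(z)=\sqrt\nu\,\Phi(z/\sqrt\nu;\,t\sqrt\nu)$. At infinity on sheet $1$ it equals $-\widehat V(z)-\nu/z+O(z^{-2})$, where $\widehat V$ does not depend on $\nu$.

Differentiate in $\nu$ at fixed $z$. The form $\partial_\nu\Phi^\nu\,dz$ is regular at the branch points and at $w=\infty$. It has simple poles at $w=\pm1$, with residues $\pm1$. It is therefore $2\,dw/(w^2-1)$.

The integral of $\Phi^\nu dz$ between the two points above the maximizer is $\nu A(t\sqrt\nu)$. The motion of the endpoints does not contribute to its derivative, because either they stay at $z=0$ or $y$ vanishes there. At $\nu=1$ we get $A+tA'/2=-2\Delta$.
\end{proof}

As $\rho\to\rho_c$, the points $w_1$ and $w_3$ merge, away from $w=1$. Since $z(w_1)=z(w_3)$, we have
\[
A=\int_{w_3}^{w_1}\big(\Phi-\Phi(w_3)\big)\,dz=O(\Delta^2).
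\]
Integrating Lemma~\ref{lem:ode} now shows that $A$ is the function used in Theorem~\ref{thm:explicit}.

The expression in~\eqref{eq:f} is convex in $\log t$. It is stationary when $\theta=-A/(tA')=A/(2A+4\Delta)$. This ratio is continuous and nonincreasing in $\rho$, and takes values in $(0,\frac12)$. It tends to $0$ at $\rho_c$. It tends to $\frac12$ at $\rho_0$, where $A$ is of order $t^{-2}$ and $\Delta=O(|\log t|)$. It is analytic on each side of $\rho=1$ and constant on neither, so it is strictly decreasing. This proves the uniqueness of $\rho$ and the formula for $f$ in Theorem~\ref{thm:explicit}.

We also need $A$ in closed form for $\rho\le1$. A primitive of $\Phi\,dz$ is
\[
-2\artanh w+\frac{\gamma w}t\Big(\frac{\kappa B_2-\kappa B_1-2B_2}{4u}+\frac{\kappa(3B_1-B_2)}{6u^2}+\frac{\kappa B_2}{3u^3}\Big).
\]
Evaluating it at $w_0$, where $u=-\kappa$, gives
\begin{equation}\label{eq:B}
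A+2\Delta=\frac{v^3\sqrt{1-\kappa}\,(8+16\kappa-6\rho-3\kappa\rho)}{12\rho^3t^2}\qquad(\rho\le1).
\end{equation}

\subsection{The spontaneous magnetization}\label{sec:magn}

We first check that the planar series depend analytically on $\varepsilon^2$ near $0$. Let $t<t'<t_c$, and let $D'$ be the planar series at $(t',\tau)$ with $\varepsilon=0$. Insert $D'$ in the right-hand side of the planar equation~\eqref{eq:tutte}, with parameters close to $(t,\tau,0)$. The strands add a term $O(\varepsilon^2D'_{\ell+1})$, by Lemma~\ref{lem:planar}(1). This is smaller than the loss of about $(t'-t)D'_{\ell+1}$ on undecorated triangles, and the ring weights do not increase.

So $D'$ is a supersolution, and it dominates the planar series for these parameters. These series have nonnegative coefficients, so they are analytic in $(t,\tau,\varepsilon^2)$. The same holds for $R$ and $S$.

Write $I_\varepsilon$ and $A_\varepsilon$ to show the dependence on $\varepsilon$. By~\eqref{eq:y}, uniformly for $x<x_*$ bounded away from $b$,
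\[
I_\varepsilon(x)=I_0(x)-\frac{\varepsilon^2tx^3x_*}{x_*-x}+O(\varepsilon^2).
\]
Suppose that $y(x_*)>0$ at $\varepsilon=0$. To leading order, the loss at $x=x_*-z$ is $y(x_*)z+\varepsilon^2tx_*^4/z$, and we minimize it over $z$. Suppose instead that $y(x_*)\le0$. Then the choice $z=\max(x_*-x_1,|\varepsilon|^{2/3})$ shows that the loss is $O(|\varepsilon|^{4/3})$. In all cases, locally uniformly in $(t,\tau)$,
\[
A_\varepsilon=A_0-2|\varepsilon|\,x_*^2\sqrt{t\max(y(x_*),0)}+o(\varepsilon).
\]

By~\eqref{eq:dict}, $\varepsilon=(1+\tau)H/3+O(H^3)$, while $\tau$ and $\Xi$ change by $O(H^2)$. The expression in~\eqref{eq:f} is convex in $\log t$, and for $H=0$ it has a unique minimizer, which is smaller than $t_c$. We may therefore compute its right derivative in $H$ at this minimizer. Using $\theta/A=1/(2A+4\Delta)$, we find
\[
M=\frac{(1+\tau)\,x_*^2\sqrt{t\max(y(x_*),0)}}{3(A+2\Delta)}.
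\]
Substituting \eqref{eq:ystar}, \eqref{eq:B}, $x_*=1/(2t\tau)$ and $\tau v=1-\tau$ completes the proof of Theorem~\ref{thm:explicit}.

\subsection{The critical curve}

\begin{proof}[End of the proof of Theorem~\ref{thm:ising}]
At $\rho=1$, equation~\eqref{eq:param} gives $v^{-2}=1+6\kappa$. Since $e^{2\beta}=1+2/v$, this is the first equation of~\eqref{eq:crit}. Put $q=1-\kappa$ and
\[
L=\frac{\artanh\sqrt q}{\sqrt q}=\sum_{j\ge0}\frac{q^j}{2j+1},\qquad B=\frac{2+13\kappa}{3\kappa(4+\kappa)}.
\]
By~\eqref{eq:B}, at $\rho=1$ we have $\Delta=\sqrt q\,L$ and $A+2\Delta=2\sqrt q\,B$. The corresponding value of $\theta$ is $\theta_c(\kappa)=\frac12(1-L/B)$, which is the second equation of~\eqref{eq:crit}.

\emph{Monotonicity of $\theta_c$.} We have $2\kappa q\,dL/d\kappa=\kappa L-1$. Hence $\theta_c'(\kappa)<0$ is equivalent to
\[
L\,(75-105q+33q^2+13q^3)>75-80q+13q^2.
\]
The cubic factor equals $16+72\kappa^2-13\kappa^3$, so it is positive. Keeping the first four terms of $L$, the difference of the two sides is at least $q^3(\frac{96}7-\frac{61}{15}q)>0$. Thus $\theta_c$ decreases from $\frac12$ to $0$, with nonzero derivative.

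\emph{The two phases.} If $v\ge1$, then $\rho>\rho_0\ge1$ for every $\theta$. If $v^2\le1/7$, then $\rho<\rho_c\le1$ for every $\theta$. In between, $\rho<1$ if and only if $\theta>\theta_c\big((v^{-2}-1)/6\big)$. So in all cases $\rho<1$ if and only if $\beta>\beta_c(\theta)$. By Theorem~\ref{thm:explicit}, this is also the condition for $M>0$.

\emph{Nondegeneracy.} We check that at $\rho=1$ both one-sided derivatives of $A/\Delta$ in $\rho$ are negative. By~\eqref{eq:Delta}, \eqref{eq:deriv} and Lemma~\ref{lem:ode},
\[
-\frac{dA}{d\rho}=\frac{16\,q^{5/2}B}{3\kappa(4+\kappa)},\qquad
-\frac{d\Delta}{d\rho}\Big|_{1^-}=\frac{2+7\kappa}{6\kappa\sqrt q},\qquad
-\frac{d\Delta}{d\rho}\Big|_{1^+}=\frac{1+8\kappa}{3\kappa\sqrt q}.
\]
The last quantity is larger than the second, so it suffices to show that
\[
(1+8\kappa)(4+\kappa)(1-L/B)<8q^3L.
\]
From $L\ge1+\frac q3+\frac{q^2}5$ we get $1-L/B\le\frac{q^3(10+3\kappa)}{5(2+13\kappa)}$. Since $\frac{1+8\kappa}{2+13\kappa}\le\frac35$, the left-hand side is at most $\frac{39}5q^3$. This proves the inequality.

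\emph{Behaviour near $\beta_c$.} At $\rho=1$, the strictly concave function $y$ vanishes at $b$ and at $x_*$, so $y'(x_*)<0$. For nearby values of $(t,\beta)$, it has a simple zero $x_0$ close to $x_*$. The functions $A_+=I(x_*)$ and $A_-=I(x_0)$ are analytic. We have $A=A_+$ for $\rho\le1$ and $A=A_-$ for $\rho\ge1$. By~\eqref{eq:ystar}, $A_--A_+$ is nonnegative and of exact order $(1-\rho)^2$.

By nondegeneracy, $-\log A_\pm$ has positive second derivative in $\log t$. Replacing $A$ by $A_\pm$ in~\eqref{eq:f} and minimizing locally thus defines functions $f_\pm(\beta)$ and minimizers $\rho_\pm(\beta)$ that are analytic near $\beta_c$. Since $\theta_c'\ne0$, implicit differentiation gives $\rho_\pm'(\beta_c)\ne0$. With Theorem~\ref{thm:explicit}, this proves (1).

Evaluating each of the two expressions at the minimizer of the other gives
\[
c\,(1-\rho_+)^2\le f_+-f_-\le C\,(1-\rho_-)^2
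\]
for some $c,C>0$. So $f_+-f_-$ is of exact order $(\beta-\beta_c)^2$. Since $f=f_-$ for $\beta\le\beta_c$ and $f=f_+$ for $\beta\ge\beta_c$, this proves (2).
\end{proof}

\section{Discussion and comparison with other approaches}\label{sec:disc}

\noindent{\bf Recurrence formulas.}
The high genus results of Budzinski and Louf~\cite{BL1,BL2} rest on recurrences that come from integrable hierarchies, in the line of~\cite{GJ,CC}. They cover triangulations and bipartite maps, and also identify local limits. Later work describes distances in these maps~\cite{Lions}, and extends the recurrences to further face degrees~\cite{Bonzom}. For the Ising model, Bousquet-M\'elou, Carrance and Louf~\cite{BMCL} obtained a recurrence from the KP equation, together with inequalities on its solution. We use none of these formulas.

Theorem~\ref{thm:explicit} is consistent with~\cite{BL1}. Let $\beta\to0$ and put $4\xi=\cosh^{-2}\Delta$. The formulas become
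\[
t^2=\frac{\xi}{(1+8\xi)^{3/2}},\qquad 1-2\theta=\frac{12\,\xi\Delta}{(1+8\xi)\sqrt{1-4\xi}},
\]
which is the parametrization found there for triangulations.

\medskip
\noindent{\bf Tutte equations and instantons.}
Loop models were formulated as matrix integrals by Kostov~\cite{Kostov}, and solved in each fixed genus by Borot and Eynard~\cite{BE}. Tutte equations have the drawback that they involve arbitrarily many boundaries. Section~\ref{sec:main} shows that, at exponential order, only the total length of these boundaries matters.

The idea that the growth in $g$ is governed by an integral of $y$ comes from physics. There it is the action of a single eigenvalue tunnelling out of the cut: see David~\cite{David}, Eynard and Zinn-Justin~\cite{EZ} for the critical $O(n)$ model, and~\cite{MSW}. Theorem~\ref{thm:main} is a rigorous form of this prediction for loop models, including the phase in which the integral stops at $x_*$. General upper bounds of the form $(2g)!\,C^g$ for topological recursion appear in~\cite{BEG}.

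Two of our tools have antecedents. The exponential tilt of the boundary length is the one behind Curien's hyperbolic triangulations~\cite{Curien}. Random walks were used to estimate a linear recurrence for one-face maps of large genus in~\cite{EFLW}.

\medskip
\noindent{\bf The Ising model on random lattices.}
The planar model was solved by Kazakov~\cite{Kazakov} and by Boulatov and Kazakov~\cite{BK}, who found a third order transition. Its critical double scaling limit is treated in~\cite{DHL}. When the genus is left free, the underlying graph is a random cubic graph and the transition is of mean-field type~\cite{BCP,DM}. In the limit $\theta\to\frac12$, Theorem~\ref{thm:explicit} gives
\[
M=\frac{(1+\tau)\sqrt{2\tau-1}}{3\tau-1}\qquad(\tau>\tfrac12),
\]
which is the magnetization of the trivalent tree. Theorem~\ref{thm:ising} shows that the mean-field jump of the specific heat persists for every $\theta>0$.

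Our estimates hold up to a factor $e^{o(n)}$ only, and we do not identify the local limit of these maps. Positivity of the weights is essential to the proof, so the antiferromagnetic model is not covered.

\end{document}
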